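\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\sym}{Sym}

\begin{document}

\title[The Feigin--Loktev conjecture in rank two]{Star Products of Rational Functions and the Feigin--Loktev Conjecture in Rank Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fusion products of irreducible modules over the simple Lie algebras of rank two. We prove that the fusion product of any three irreducible $sl_3$-modules is associative and independent of the evaluation points. For each of $A_2$, $B_2$, $G_2$, we exhibit six modules whose fusion product depends on the points, and twelve modules for which the graded character depends on the points. Hence $sl_2$ is the only simple Lie algebra for which all fusion products of irreducible modules are independent of the points.
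\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra, and let $V=V_{\lambda_1}\otimes\ldots\otimes V_{\lambda_l}$ be a product of finite-dimensional irreducible modules. For distinct points $z=(z_1,\ldots,z_l)$, the current algebra $\g[t]$ acts on $V$ by
\begin{equation}\label{action}
x\,t^k\ \mapsto\ z_1^k\,x^{(1)}+\ldots+z_l^k\,x^{(l)} .
\end{equation}
The product $v$ of the highest weight vectors generates $V$, so the degree in $t$ filters $V$. The associated graded module
$$\F(z)=(V_{\lambda_1}*\ldots*V_{\lambda_l})(z)$$
is the fusion product of Feigin and Loktev \cite{fl}. Its graded multiplicities generalize the Kostka polynomials. According to \cite[Conjecture 1.8]{fl}, fusion products are associative and do not depend on $z$.

Independence of $z$ is known for $sl_2$ \cite{fl}, for Kirillov--Reshetikhin modules \cite{ak}, \cite{dk}, \cite{naoi}, and for various products related to Weyl and Demazure modules \cite{cl}, \cite{fol}, \cite{cv}, \cite{dum}. For two factors it is automatic, and in rank two such products were studied by Barth and Kus \cite{bk}. The general conjecture is listed as open in \cite{ffle} and in the recent paper \cite{km}.

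Here we decide the conjecture in rank two. For $sl_3$ the answer depends on the number of factors. The conjecture is {\em true} for three factors with arbitrary highest weights (Theorem \ref{three}), and the proof gives the graded character. It is {\em false} for the six factors with highest weights
\begin{equation}\label{weights}
(1,1),\quad (3,0),\quad (4,1),\quad (3,3),\quad (1,4),\quad (0,3).
\end{equation}
Namely, the isomorphism class of their fusion product determines the number $(z_1-z_2)/(z_3-z_2)$ (Theorem \ref{six}). If each of these weights is taken twice, then even the graded character depends on the points (Theorem \ref{twelve}). The same weights work for $B_2$ and $G_2$, and therefore for every $\g\neq sl_2$.

Our method comes from the work of Rim\'anyi, Stevens and Varchenko \cite{rsv}. They realize the dual of the enveloping algebra of the nilpotent subalgebra by symmetric rational functions, so that the dual of the coproduct becomes a star multiplication. They then obtain the dual PBW basis as star products of simple `atoms'. We construct atoms which depend on the evaluation points, but whose leading terms do not. In the six-factor example, two different products of atoms have the same leading term, and the leading term of their difference remembers the points.

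Rational functions were used for current algebras by Feigin and Stoyanovsky \cite{fs}, and for fusion products by Ardonne and Kedem \cite{ak}. The successive restriction to diagonals in Section \ref{prop} is the technique of those papers; see \cite{fjmmt} for two commuting currents. For three factors we also use the PBW degeneration of Feigin, Fourier and Littelmann \cite{ffl}.

We do not know whether the conjecture holds for four or five $sl_3$-modules. For $B_2$ and $G_2$ we leave open the cases of three, four and five factors.

\section{Filtrations, root vectors and other conventions}

\subsection{The fusion filtration}\label{filt}
Let $\g=\n\oplus\h\oplus\n_+$, where $\n$ is the negative part. Let $U=U(\n[t])=\oplus_d U_d$ be graded by the degree in $t$. By the PBW theorem, the fusion filtration is $F^d=U_{\leq d}\,v$.

Let $I(z)\subset U$ be the annihilator of $v$ in $\F(z)$. Thus $u\in U_d$ lies in $I(z)$ if and only if $uv\in F^{d-1}$. In $\F(z)$ the vector $v$ spans its weight space and is killed by $\n_+[t]$ and $t\h[t]$. Therefore
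$$\F(z)\simeq\F(z')\ \text{ as $\g[t]$-modules}\quad\Longleftrightarrow\quad I(z)=I(z').$$

We say that $\phi\in V^*$ has {\em order at least $d$} if $\phi(F^{d-1})=0$. For such $\phi$, consider the functional $u\mapsto\phi(uv)$ on $U_d$. These functionals form the orthogonal complement of $I(z)\cap U_d$.

\subsection{Two commuting root vectors}\label{roots}
Suppose that $\g\ne sl_2$. Choose simple roots $\alpha_1,\alpha_2$ with $\langle\alpha_1,\alpha_2^\vee\rangle=-1$, and write $(m,n)$ for the weight $m\omega_1+n\omega_2$. We always put
$$\lambda_s=(m_s,n_s),\qquad N_s=m_s+n_s .$$
Consider the part of $V$ with weights in $\sum\lambda_s-\N\alpha_1-\N\alpha_2$. It coincides, as a filtered space, with the corresponding tensor product for the subalgebra with simple roots $\alpha_1,\alpha_2$. The same holds for the corresponding part of $I(z)$. So it is enough to prove Theorems \ref{six} and \ref{twelve} in rank two, and in all proofs we assume that $\g$ has rank two.

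Let $\gamma=s_1(\alpha_2)$, so that $\gamma^\vee=\alpha_1^\vee+\alpha_2^\vee$. Let $X,W\in\n$ be root vectors of weights $-\alpha_1$ and $-\gamma$. They commute. In $V_{(m,n)}$ the vector $X^av$ is killed by $e_\gamma$, and $\gamma^\vee$ acts on it by $m+n-a$. Hence
\begin{equation}\label{vanish}
X^aW^cv=0\ \text{ in }V_{(m,n)}\qquad\text{if } a>m \text{ or } a+c>m+n .
\end{equation}

\subsection{The star multiplication}
Consider rational functions which are symmetric in $x_1,\ldots,x_a$ and symmetric in $w_1,\ldots,w_c$. We call $(a,c)$ the {\em content} of such a function. If $R,R'$ have contents $(a,c)$, $(a',c')$, then $R*R'$ is the function of content $(a+a',c+c')$ obtained by summing $RR'$ over all ways of distributing the variables between the two factors, cf. \cite[Section 2.3]{rsv}.

Rational functions will be expanded at infinity. The symbol $\res$ denotes the coefficient of the product of the inverses of all the variables.

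\section{The dual of the tensor product. Atoms}

\subsection{Matrix coefficients}
Let $G_-=\exp\n$. We identify $\phi\in V_\lambda^*$ with the function $g\mapsto\phi(gv)$ on $G_-$. Then $1\in V_\lambda^*$ and $V_\lambda^*\cdot V_\mu^*\subset V_{\lambda+\mu}^*$.

Let $v_0\in V_{\omega_1}$ be the highest weight vector, and put $v_1=Xv_0$, $v_2=Wv_0$. Let $v_i^*$ be the dual weight covectors. Define functions $\xi,\eta,\zeta$ on $G_-$ by
$$\big(v_j^*(gv_i)\big)_{i=0,1;\ j=0,1,2}=\begin{pmatrix}1&\xi&\zeta\\0&1&\eta\end{pmatrix}.$$
The entries of the first row lie in $V_{\omega_1}^*$. The $2\times2$ minors lie in $V_{\omega_2}^*$, because $v_0\wedge v_1$ is a highest weight vector of weight $2\omega_1-\alpha_1=\omega_2$. By (\ref{vanish}), at $g=\exp(aX+cW)$ we have $\xi=a$, $\zeta=c$, $\eta=0$.

In the same way, $\phi\in V^*$ is a function on $G_-^l$. For $g\in\exp\n[t]$ we have
$$\phi(gv)=\phi(g(z_1),\ldots,g(z_l)),$$
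so $\phi$ can also be regarded as a function on $\exp\n[t]$. Functions on $\exp\n[t]$ are graded by rescaling $t$, and we call this grading the {\em loop degree}. For example, if $\xi(g(t))=\xi(t)=\sum\xi_kt^k$, then $\xi_k$ has loop degree $k$. We define $\eta(t)$, $\zeta(t)$, $\eta_k$, $\zeta_k$ similarly.

The algebra $U$ is spanned by powers of elements of $\n[t]$. Hence $\phi$ has order at least $d$ if and only if it has no terms of loop degree less than $d$.

\subsection{The rational functions of a functional}
Put
$$X(x)=\sum_{k\geq0}(Xt^k)\,x^{-k-1}=\sum_s\frac{X^{(s)}}{x-z_s},$$
and define $W(w)$ similarly. For $\phi\in V^*$, let $R_\phi=\sum_{a,c}R_\phi^{a,c}$, where
$$R_\phi^{a,c}=\phi\big(X(x_1)\ldots X(x_a)W(w_1)\ldots W(w_c)\,v\big).$$
If $\phi$ has order at least $d$, then all terms of $R^{a,c}_\phi$ have degree at most $-d-a-c$. The terms of exactly this degree depend only on the functional $u\mapsto\phi(uv)$ on $U_d$.

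\begin{lemma}\label{product} {\rm (Product formula.)} We have $R_{\phi\psi}=R_\phi*R_\psi$.
\end{lemma}

\begin{proof} Expanding the exponential, we get
\begin{equation}\label{expand}
\phi\big(e^{\xi(t)X+\zeta(t)W}v\big)=\sum_{a,c}\frac1{a!\,c!}\res\Big(R_\phi^{a,c}\prod_i\xi(x_i)\prod_j\zeta(w_j)\Big).
\end{equation}
This identity determines $R_\phi^{a,c}$ among symmetric series containing only negative powers of each variable. Now multiply the identities for $\phi$ and $\psi$.
\end{proof}

\subsection{Atoms}
Let $S_1,S_2\subset\{1,\ldots,l\}$ be disjoint sets with $k_1$ and $k_2$ elements, and let $p_i(t)=\prod_{s\in S_i}(t-z_s)$. Let $a,c\geq0$ satisfy
\begin{equation}\label{decay}
k_1>2a+c-2\ \text{ if }a>0,\qquad k_1+k_2>a+2c-2\ \text{ if }c>0 .
\end{equation}
Consider triples of polynomials $h_0,h_1,h_2$ in $t$ of degrees less than $k_1+k_2-a-c$, $k_2+a$ and $c$, respectively. Consider the linear map
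$$(h_0,h_1,h_2)\mapsto\big(h_0+h_1\xi(t)+h_2\zeta(t)\bmod p_1p_2,\ \ h_1+h_2\eta(t)\bmod p_2\big).$$
Its source and target have dimension $k_1+2k_2$. Its determinant $\tau$ in the monomial bases will be called the {\em atom of content $(a,c)$ and type $(k_1,k_2)$ attached to $S_1,S_2$}.

\begin{lemma}\label{atom} Let $d=ak_1+c(k_1+k_2)-a^2-ac-c^2$.
\begin{enumerate}
\item The atom $\tau$ lies in $\bigotimes_{s\in S_1}V_{\omega_1}^*\otimes\bigotimes_{s\in S_2}V_{\omega_2}^*$.
\item It has no terms of loop degree less than $d$. Its part of loop degree $d+j$ is a homogeneous polynomial of degree $j$ in the points $z_s$. In particular, its part of loop degree $d$ depends only on the content and the type.
\item Up to a sign depending only on the content and the type,
$$R_\tau=\frac{\prod_{i<i'}(x_i-x_{i'})^2\prod_{j<j'}(w_j-w_{j'})^2\prod_{i,j}(x_i-w_j)}{\prod_{i=1}^ap_1(x_i)\ \prod_{j=1}^cp_1(w_j)p_2(w_j)} .$$
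\end{enumerate}
\end{lemma}

From now on we include this sign in $\tau$.

\begin{proof}
(1) Use the values at the points $z_s$ as coordinates on the target. This multiplies $\tau$ by a non-zero number. An index $s\in S_1$ gives one row, which is linear in $(1,\xi(z_s),\zeta(z_s))$. An index $s\in S_2$ gives two rows, obtained by applying the same linear map to $(1,\xi(z_s),\zeta(z_s))$ and to $(0,1,\eta(z_s))$. So $\tau$ is linear in the minors of these two vectors.

(3) Put $\eta=0$ and write $h_1=h_1'+p_2h_1''$ with $\deg h_1'<k_2$. Up to sign, $\tau$ is the determinant of the map $(h_1'',h_2)\mapsto p_2h_1''\xi+h_2\zeta$. The values are taken modulo $p_1p_2$ and modulo polynomials of degree less than $k_1+k_2-a-c$. On this quotient the functionals $h\mapsto\res (t^kh/p_1p_2)$, $0\le k<a+c$, are unitriangularly related to the monomial coordinates. Hence
\begin{equation}\label{hankel}
\tau|_{\eta=0}=\pm\det\Big(\res\frac{t^{k+i}\xi}{p_1}\ \Big|\ \res\frac{t^{k+j}\zeta}{p_1p_2}\Big),
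\end{equation}
with rows $0\le k<a+c$ and columns $0\le i<a$, $0\le j<c$.

Use a separate variable $x_i$ or $w_j$ in each column. The sum over the rows gives the Vandermonde determinant of all $a+c$ variables. Symmetrization then gives the Vandermonde determinants of the $x$'s and of the $w$'s, divided by $a!c!$. We obtain (\ref{expand}) with the stated function. By (\ref{decay}), its expansion contains only negative powers of each variable.

(2) Give the points $z_s$ degree $-1$, and give $\xi_k,\eta_k,\zeta_k$ degree $k$. The coefficient of $t^i$ in the image of $t^j$ is then homogeneous of degree $i-j$. So $\tau$ is homogeneous, and its degree $d$ is read off from (3).
\end{proof}

\begin{example}\rm For content $(1,1)$ and $S_1=\{1,2\}$, $S_2=\emptyset$, we have
$$\tau=\frac{\xi(z_2)\zeta(z_1)-\xi(z_1)\zeta(z_2)}{z_1-z_2}=\xi_0\zeta_1-\xi_1\zeta_0+\ldots,\qquad R_\tau=\frac{x-w}{p_1(x)p_1(w)}.$$
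\end{example}

\section{Properties of the rational functions}\label{prop}

\subsection{Restriction to diagonals}
For $a,c\in\{4,5,6\}$, consider the following restriction of $R_\phi^{6,6}$:
$$\rho_{a,c}=\phi\big(X(x)^aX(x')^{6-a}W(w)^cW(w')^{6-c}\,v\big).$$
We call $a,6-a,c,6-c$ the {\em sizes} of the variables $x,x',w,w'$. Put $\rho_{7,c}=\rho_{a,7}=0$, and let $D_{a,c}$ be the product over all $s$ of
$$(x-z_s)^{\min(a,m_s)}(x'-z_s)^{\min(6-a,m_s)}(w-z_s)^{\min(c,N_s)}(w'-z_s)^{\min(6-c,N_s)} .$$

By a {\em pair} we mean one of $(x,w)$, $(x,w')$, $(x',w)$, $(x',w')$. Two different pairs are {\em adjacent} if they share a variable, and {\em opposite} otherwise. A polynomial has {\em multiplicities $(e_s)$ on the pair $(x,w)$} if, for every $s$, it vanishes to order at least $e_s$ along the plane $x=w=z_s$. The same terminology applies to the other pairs. Negative multiplicities are replaced by zero.

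\begin{lemma}\label{restrict} If $\rho_{a+1,c}=\rho_{a,c+1}=0$, then
$$\rho_{a,c}=(x-x')^{12-2a}(w-w')^{12-2c}\,P_{a,c}/D_{a,c},$$
where $P_{a,c}$ is a polynomial. On a pair of variables of sizes $i,j$, it has multiplicities
$$e_s=\min(i,m_s)+\min(j,N_s)-N_s .$$
\end{lemma}

\begin{proof}
Expand the currents as sums over $s$. In a non-zero term, let $i_s,j_s$ be the orders of the poles at $z_s$ in the two variables of the pair. By (\ref{vanish}),
$$i_s\le\min(i,m_s),\qquad j_s\le\min(j,N_s),\qquad i_s+j_s\le N_s.$$
So $D_{a,c}\rho_{a,c}$ is a polynomial with the stated multiplicities.

Now specialize the $w$'s in $R_\phi^{6,6}$ as in $\rho_{a,c}$. If $a<6$, the resulting symmetric function of $x_1,\ldots,x_6$ vanishes for $x_1=\ldots=x_{a+1}$. On this diagonal its first $a+1$ partial derivatives are equal and have sum zero, so they vanish too. Hence, for $x_1=\ldots=x_a=x$, the function is divisible by $\prod_{i>a}(x_i-x)^2$. This gives the power of $x-x'$, and the power of $w-w'$ is obtained in the same way. Division by these factors does not change the multiplicities.
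\end{proof}

\subsection{Removing linear factors}
Let $P$ have multiplicities $(e_s)$ on $(x,w)$. Then $P|_{x=w=u}$ is divisible by $\prod_s(u-z_s)^{e_s}$. We call the quotient the {\em trace} of $P$ on $(x,w)$. We will use the following elementary rules, for any of the four pairs.
\begin{itemize}
\item[(a)] The trace has degree at most $\deg P-\sum e_s$. It keeps the multiplicities of $P$ on the opposite pair. On an adjacent pair they drop by at most $e_s$.
\item[(b)] If the trace is zero, for instance if $\sum e_s>\deg P$, then we can {\em remove} $x-w$, that is, divide $P$ by it. This lowers the degree and each $e_s$ by one. The multiplicities on the other pairs are unchanged.
\item[(c)] Let $u,u',u''$ be different variables and $z\ne z'$. A polynomial of degree at most one which vanishes for $u=u'=z$ and for $u=u''=z'$ is zero.
\end{itemize}

\section{Fusion products of six and of twelve modules}

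In this section $\g$ is any simple Lie algebra other than $sl_2$, and $\lambda_1,\ldots,\lambda_6$ are the weights (\ref{weights}), in that order. Thus
$$(m_s)=(1,3,4,3,1,0),\qquad (N_s)=(2,3,5,6,5,3).$$

\begin{theorem}\label{six} If the fusion products $V_{\lambda_1}*\ldots*V_{\lambda_6}$ at $z$ and at $z'$ are isomorphic as $\g[t]$-modules, then
$$\frac{z_1-z_2}{z_3-z_2}=\frac{z'_1-z'_2}{z'_3-z'_2}.$$
\end{theorem}

\begin{theorem}\label{twelve} Place two copies of $V_{\lambda_s}$ at the points $z_s$ and $\tilde z_s$, for $s=1,\ldots,6$, all twelve points being distinct. If $\tilde z_s=-z_s$ for all $s$, then the graded character of the fusion product differs from its value at generic points.
\end{theorem}

For $sl_2$, independence of the points is proved in \cite[Section 2.1]{fl}. So we get the following.

\begin{corollary} All fusion products of irreducible $\g$-modules are independent of the points if and only if $\g=sl_2$.
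\end{corollary}

Any two pairs of distinct points differ by an affine change of $t$. Hence an iterated two-fold fusion product, with a fixed bracketing, does not depend on any parameters. So Theorem \ref{six} also disproves the associativity part of the conjecture for every $\g\neq sl_2$.

\subsection{Two products of atoms}
Consider the following two tables.
$$
\begin{array}{c|c|c|cccccc|cccccc}
\text{content}&\text{type}&d&\multicolumn{6}{c|}{\text{Table I}}&\multicolumn{6}{c}{\text{Table II}}\\ \hline
(1,0)&(1,0)&0& 0&0&0&1&0&0& 0&0&1&0&0&0\\
(2,0)&(3,0)&2& 0&1&1&1&0&0& 0&0&1&1&1&0\\
(2,1)&(4,1)&6& 0&1&1&1&1&2& 1&1&1&1&2&0\\
(1,2)&(3,3)&8& 1&1&1&2&2&2& 2&1&1&1&2&2\\
(0,2)&(1,4)&6& 2&0&1&2&2&2& 0&1&2&2&2&2\\
(0,1)&(0,3)&2& 0&0&2&2&2&0& 0&0&0&2&2&2
\end{array}
$$
A row of a table encodes the atom of the given content for which $S_i$ is the set of positions of the entry $i$. Condition (\ref{decay}) holds in every row. Let $\phi_{\rm I}$ and $\phi_{\rm II}$ be the products of the six atoms of Table I and of Table II. In both tables, column $s$ contains at most $m_s$ ones and at most $n_s$ twos. Hence $\phi_{\rm I},\phi_{\rm II}\in V^*$.

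Put $M=(x-w)^2(x-w')(x'-w)$, and
\begin{align*}
Q_{\rm I}(z)&=(x'-z_1)(x-z_3)(w-z_2)(w'-z_2),\\
Q_{\rm II}(z)&=(w'-z_1)(w-z_3)(x-z_2)(x'-z_2).
\end{align*}
The difference $Q_z=Q_{\rm I}(z)-Q_{\rm II}(z)$ is a cubic with leading part
\begin{equation}\label{top}
(z_1-z_2)\,xw(x'-w')+(z_3-z_2)\,x'w'(x-w).
\end{equation}

\begin{lemma}\label{exist} The functional $\phi_{\rm I}-\phi_{\rm II}$ has order at least $25$. For $\phi_{\rm I}$ and $\phi_{\rm II}$, the polynomial $P_{4,4}$ is equal to $48^2MQ_{\rm I}(z)$ and $48^2MQ_{\rm II}(z)$, respectively.
\end{lemma}

\begin{proof}
Corresponding rows of the two tables have the same type, and the numbers $d$ add up to $24$. So the first statement follows from Lemma \ref{atom}(2).

We compute $\rho_{4,4}$ by Lemma \ref{product}. The function of an atom vanishes if two of its $x$'s or two of its $w$'s coincide. Hence $\rho_{5,4}=\rho_{4,5}=0$. Moreover, in a non-zero term of $\rho_{4,4}$, the variable $x$ goes to rows 1--4, $x'$ to rows 2--3, $w$ to rows 3--6, and $w'$ to rows 4--5. There are $(4!\,2!)^2$ such terms, all equal. Their numerator is $(x-x')^4(w-w')^4M$. The exponents of the factors at $z_1,\ldots,z_6$ in the denominator are
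$$
\begin{array}{c|cccc}
&x&x'&w&w'\\ \hline
\text{Table I}&133310&022210&224443&212222\\
\text{Table II}&124310&112210&233443&122222\\
D_{4,4}&134310&122210&234443&222222
\end{array}
$$
Comparison with the last line gives the result.
\end{proof}

\subsection{The proofs of Theorems \ref{six} and \ref{twelve}}
Lemma \ref{restrict} gives the following multiplicities of $P_{a,c}$ at $z_1,\ldots,z_5$.
\begin{equation}\label{mult}
\begin{array}{c|cccc}
(a,c)&(x,w)&(x,w')&(x',w)&(x',w')\\ \hline
(4,4)&13310&12100&12100&11000\\
(5,4)&13310&12100&11000&10000\\
(4,5)&13421&01000&12211&00000\\
(5,5)&13421&01000&11101&00000
\end{array}
\end{equation}
For $a=6$, the first two columns are the same as for $a=5$. For $c=6$, the multiplicity on $(x,w)$ at $z_3$ is $4$.

\begin{lemma}\label{cubic} Let $P$ have degree at most $7$ and multiplicities $13310$, $12100$, $12000$, $11000$ on the four pairs, in the order of (\ref{mult}). Then $P$ is a constant multiple of $MQ_z$.
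\end{lemma}

\begin{proof}
Remove $x-w$. The degree is now at most $6$, and the multiplicities on $(x,w)$ are $02200$.

The trace on $(x,w')$ has degree at most $2$ in $u,x',w$. It has multiplicities $12000$ on $(x',w)$, so it is divisible by $x'-w$. The quotient vanishes for $x'=w=z_2$ and for $u=w=z_3$. It is zero by (c). Remove $x-w'$.

The trace on $(x',w)$ now has degree at most $2$ in $u,x,w'$. It vanishes to order two for $x=u=z_3$, so it is a quadratic form in $x-z_3$ and $u-z_3$. It also vanishes for $x=w'=z_2$, hence it is zero. Remove $x'-w$.

The trace on $(x,w)$ is now a constant which vanishes for $x'=w'=z_1$. Remove $x-w$ again. We have obtained $P=MQ$, where $\deg Q\le3$ and $Q$ has multiplicities
\begin{equation}\label{qmult}
01100,\qquad 01000,\qquad 01000,\qquad 11000 .
\end{equation}

Translate the variables so that $z_2=0$. The four conditions at $z_2$ give $Q=xx'L+ww'L'$, with $L,L'$ of degree at most one. On the plane $x'=w'=z_1$ we get $(L,L')=c_1(w,-x)$. On the plane $x=w=z_3$ we get $(L,L')=c_3(w',-x')$. At the common point of the planes this gives $c_1z_3=c_3z_1$. The two planes span the affine space, so $c_1$ determines $Q$. Since $Q_z$ has multiplicities (\ref{qmult}), $Q$ is a multiple of $Q_z$.
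\end{proof}

\begin{lemma}\label{unique} If $\phi\in V^*$ has order at least $25$, then $\rho_{a,c}=0$ for $(a,c)\neq(4,4)$, and $P_{4,4}$ is a constant multiple of $MQ_z$.
\end{lemma}

\begin{proof}
We use descending induction on $a+c$, so that Lemma \ref{restrict} applies at every step. The degree of $D_{a,c}$ in $x,x'$ is $20,17,12$ for $a=4,5,6$. Its degree in $w,w'$ is $32,29,24$ for $c=4,5,6$. Since $\deg\rho_{a,c}\le-37$, we have the following upper bounds for $\deg P_{a,c}$.
$$
\begin{array}{c|ccc}
&c=4&c=5&c=6\\ \hline
a=4&7&6&3\\
a=5&6&5&2\\
a=6&3&2&-1
\end{array}
$$

For $c=6$ and for $(a,c)=(6,5)$, the multiplicity $4$ exceeds the degree, so $P_{a,c}=0$. For $(6,4)$, remove $x-w'$. Then the multiplicity $3$ exceeds the degree.

For $(5,5)$, rule (b) allows us to remove successively $x-w$, $x-w$, $x'-w$, $x-w$. What remains has degree at most one, and vanishes for $x=w=z_3$ and for $x=w'=z_2$. It is zero by (c).

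For $(4,5)$, remove $x-w$, $x-w$, $x'-w$. The degree is now at most $3$, and the multiplicities on the first three pairs are $01200$, $01000$, $01100$. The trace on $(x',w)$ has degree at most one, and vanishes for $x=u=z_3$ and for $x=w'=z_2$. So it is zero. Remove $x'-w$, then $x-w$, and finish as in the case $(5,5)$.

For $(5,4)$, Lemma \ref{cubic} applies to $(x'-z_2)P_{5,4}$. Since $MQ_z$ is not divisible by $x'-z_2$, we get $P_{5,4}=0$. Finally, Lemma \ref{cubic} applies to $P_{4,4}$.
\end{proof}

\noindent{\sl Proof of Theorem \ref{six}.}
Suppose that $I(z)=I(z')$, and take $\phi=\phi_{\rm I}-\phi_{\rm II}$ at the points $z$. By Section \ref{filt}, there is a functional $\phi'$ of order at least $25$ at the points $z'$ which defines the same functional on $U_{25}$. So the functions $\rho_{4,4}$ of $\phi$ and $\phi'$ have the same part of degree $-37$. The leading part of $D_{4,4}$ does not depend on the points. By Lemmas \ref{exist} and \ref{unique}, the form (\ref{top}) for $z$ is therefore a multiple of the same form for $z'$. \qed

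\medskip

We turn to twelve factors. The multiplicities (\ref{mult}) now hold both at $z_s$ and at $\tilde z_s$. Put $\pi_s(u)=(u-z_s)(u-\tilde z_s)$. For a polynomial $Q(x,x',w,w')$, let $\delta Q$ be the restriction of $\partial Q/\partial x'$ to the line $x=x'=w=w'=u$.

\begin{lemma}\label{quintic} Let $\phi$ be a functional of order at least $75$ on the product of the twelve modules. Then $\rho_{a,c}=0$ for $(a,c)\ne(4,4)$, and $P_{4,4}=MQ$ with $\deg Q\le5$. If $\pi_1,\pi_2,\pi_3$ are linearly independent, then $\delta Q=0$.
\end{lemma}

\begin{proof}
The degrees of the denominators are doubled, and $\deg\rho_{a,c}\le-87$. The bounds for $\deg P_{a,c}$ become $9$ for $(4,4)$, $5$ for $(5,4)$ and $(4,5)$, and $1$ for $(5,5)$. The other bounds are negative.

For $(5,5)$, the multiplicity $4$ exceeds the degree. For $(4,5)$, remove $x-w$ three times and $x'-w$ twice. For $(5,4)$, remove $x-w$ three times and $x-w'$ twice. In both cases what remains is a constant with a positive multiplicity, hence zero.

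For $(4,4)$, remove $x-w$. The trace on $(x,w)$ is then a constant with a positive multiplicity on the opposite pair. So we can remove $x-w$ again, and then $x-w'$ and $x'-w$. Thus $P_{4,4}=MQ$, where $\deg Q\le5$ and $Q$ has multiplicities (\ref{qmult}) at both sets of points.

On the line $x=x'=w=w'$ the polynomial $Q$ has six zeros, so it vanishes there. For $x=w=w'=u$ it is therefore a constant multiple of $\pi_2(u)\pi_3(u)(x'-u)$. Hence $\delta Q=c'\pi_2\pi_3$ for a constant $c'$. Similarly, $\partial Q/\partial x=c\,\pi_1\pi_2$ on the line.

If $z$ is a root of $\pi_2$, then $Q$ lies in the ideal generated by $(x-z)(x'-z)$ and $(w-z)(w'-z)$. So the restriction of $\partial Q/\partial x-\partial Q/\partial x'$ to the line has a double zero at $z$. This means that $\pi_2$ divides $c\pi_1-c'\pi_3$. Linear independence gives $c'=0$.
\end{proof}

\noindent{\sl Proof of Theorem \ref{twelve}.}
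Let $\tilde z=-z$. For $y\in\CC^6$, let $\Phi(y)$ be the product of six atoms with the same contents as before and with doubled types. Each atom is attached to the points $y_s$ according to Table I, and to the points $-y_s$ according to Table II. For every $\epsilon\in\{\pm1\}^6$ we have $\Phi(\epsilon z)\in V^*$, where $\epsilon z=(\epsilon_sz_s)$.

By Lemma \ref{atom}(2), $\Phi=\sum_{j\geq0}\Phi_j$, where $\Phi_j$ has loop degree $72+j$ and is homogeneous of degree $j$ in $y$. If all $y_s$ are equal to $u$, then the polynomials $p_1,p_2$ of every atom are powers of $t^2-u^2$. So $\Phi(u,\ldots,u)$ is even in $u$, and $\Phi_1(1,\ldots,1)=0$. Put
$$\psi=2^{-6}\sum_\epsilon\Big(\sum_s\frac{\epsilon_s}{z_s}\Big)\Phi(\epsilon z).$$
The terms with even $j$ cancel, and the term with $j=1$ gives $\Phi_1(1,\ldots,1)=0$. Hence $\psi$ has order at least $75$.

As in Lemma \ref{exist}, the polynomial $Q$ of $\Phi(y)$, for $y=\epsilon z$, is $48^2Q_{\rm I}(y)Q_{\rm II}(-y)$. We have
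$$\delta\big(Q_{\rm I}(y)Q_{\rm II}(-y)\big)=(u+y_1)\,\pi_2^2\pi_3+(u-y_2)\,\pi_1\pi_2\pi_3 .$$
Therefore, for $\psi$,
$$\delta Q=48^2(\pi_2-\pi_1)\pi_2\pi_3=48^2(z_1^2-z_2^2)\pi_2\pi_3\neq0 .$$

Suppose that $\dim F^{74}$ takes its generic value at our configuration. Then, near this configuration, the annihilators of $F^{74}$ form a holomorphic subbundle of the trivial bundle with fiber $V^*$. Extend $\psi$ to a local section. By Lemma \ref{quintic}, this section has $\delta Q=0$ on a dense set. By continuity, $\delta Q=0$ for $\psi$, a contradiction. \qed

\section{Fusion products of three $sl_3$-modules}

\begin{theorem}\label{three} Let $V_1,V_2,V_3$ be finite-dimensional irreducible $sl_3$-modules. Then the graded $sl_3[t]$-module $(V_1*V_2*V_3)(z)$ does not depend on $z$. It is isomorphic to $(V_1*V_2)*V_3$ and to $V_1*(V_2*V_3)$.
\end{theorem}

We first find a basis of $V$ of small total degree. Then we show that its determinant is divisible by a product of differences $z_s-z_{s'}$ of the same degree.

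We use the following notation. For $A\in\N^3$, let $|A|=\sum A_s$, and let $z^A$ be the collection in which $z_s$ occurs $A_s$ times. Inequalities and minima of vectors are taken coordinatewise. We write $A\sim A'$ if $|A|=|A'|$ and the two vectors agree in exactly one coordinate. Sums over $A\sim A'$ run over unordered pairs.

For $\nu\in\N^3$, put $\kappa_r(\nu)=\sum_s\min(\nu_s,r)-2r$ and
$$\M(\nu)=\{(a,r,k)\in\N^3\ :\ k\le\kappa_r(\nu),\ \ r\le a\le|\nu|-r\}.$$
Note that $\kappa_r(\nu)\le r$. To a triple $b=(a,r,k)$ with $k\le r\le a$ we assign the degree $\deg b=r+k$ and the polynomial
$$\sigma_b=\sym\,(x_1^2\ldots x_k^2\,x_{k+1}\ldots x_r),$$
where $\sym$ is the sum over all permutations of $x_1,\ldots,x_a$. Triples with the same $a$ are ordered by increasing degree, and then by decreasing $k$. The properties of $\M(\nu)$ that we need are proved in Lemma \ref{sl2} of the Appendix.

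Let $V_s$ have highest weight $(m_s,n_s)$, and regard $m,n,N$ as vectors. For $0\le Z\le N$, put
$$\B_Z=\M(\min(Z,m))\times\M(\min(N-Z,n)).$$
The degree of an element of $\B_Z$ is the sum of the degrees of its two components. Define
\begin{equation}\label{T}
T=\sum_Z\sum_{\beta\in\B_Z}\deg\beta+\sum_{Z\sim Z'}|\B_Z\cap\B_{Z'}| .
\end{equation}
Let $T_{12}$ be the same number with $V_3$ replaced by the trivial module. Define $T_{13}$ and $T_{23}$ similarly.

\begin{lemma}\label{add} We have $T=T_{12}\dim V_3+T_{13}\dim V_2+T_{23}\dim V_1$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of $(A,B,Z)\in(\N^3)^3$ with
$$Z\le N,\qquad A\le\min(Z,m),\qquad B\le\min(N-Z,n).$$
For each $s$, there are $\dim V_s$ choices of $(A_s,B_s,Z_s)$. By Lemma \ref{sl2}(1,2), the first sum in (\ref{T}) counts the unordered pairs of points of $\Sigma$ which differ only by a move $A\sim A'$, or only by a move $B\sim B'$. The moves fixing the third coordinate contribute $\dim V_3$ times the first sum for $T_{12}$.

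By Lemma \ref{sl2}(3), the terms of the second sum with $Z_3=Z_3'$ contribute $\dim V_3$ times the second sum for $T_{12}$. The other two coordinates are treated in the same way.
\end{proof}

\subsection{A basis of small degree}

\begin{lemma}\label{upper} For fixed distinct $z_1,z_2,z_3$, there are homogeneous elements $u_i\in U$ such that the vectors $u_iv$ form a basis of $V$ and $\sum\deg u_i\le T$.
\end{lemma}

\begin{proof}
Let $Y\in\n$ be a root vector of weight $-\alpha_2$. By \cite{ffl}, the associated graded module of $V_{(m,n)}$ for the PBW filtration is
$$\CC[X,Y,W]\big/\big(X^{m+1},\ Y^{n+1},\ (X,Y,W)^{m+n+1}\big).$$
Consider the tensor product of these modules over the abelian Lie algebra spanned by $Xt^k,Yt^k,Wt^k$. It is enough to find the required elements for this product, homogeneous also in the PBW degree. Indeed, their lifts to $U$ then give a basis of $V$.

The product has the basis $\bigotimes_sX^{A_s}Y^{B_s}W^{Z_s-A_s}$, with $(A,B,Z)\in\Sigma$. Apply formula (\ref{eval}) of the Appendix to each of $X,Y,W$. Polynomials in $Xt^k,Yt^k,Wt^k$ become polynomials symmetric in each of three groups of variables $x,y,w$, and the degree in $t$ becomes the usual degree. Up to non-zero normalizations, applying such a polynomial to $v$ amounts to evaluating it at $(z^A,z^B,z^{Z-A})$, on the part of $\Sigma$ with the right numbers of variables.

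So we need a basis of the functions on $\Sigma$ made of such polynomials, with total degree at most $T$. They need not be homogeneous: by multilinearity of the determinant, each can be replaced by one of its homogeneous components.

For $\beta=(b,b')$ and $h\in\N$, let
$$K(\beta,h)=\{Z\ :\ 0\le Z\le N,\ \ |Z|=h,\ \ \beta\in\B_Z\}.$$
The condition $\beta\in\B_Z$ consists of inequalities of the forms $\sum_s\min(Z_s,c_s)\geq d$ and $\sum_s\min(N_s-Z_s,c_s)\geq d$. Each of them is a system of bounds on sums of some of the $Z_s$. There are only three coordinates, and their sum is fixed. Therefore $K(\beta,h)$ has the form
$$\{Z\ :\ L\le Z\le L',\ \ |Z|=h\}.$$
The power sums of $z^Z$ and of $z^{Z-L}$ differ by constants. So Lemma \ref{sl2}(1,2), for $\nu=L'-L$, gives symmetric polynomials $\chi$ in $h$ variables whose values at $z^Z$ form a basis of the functions on $K(\beta,h)$. Their total degree is at most the number of pairs $Z\sim Z'$ in $K(\beta,h)$.

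Consider all products
$$\sigma_b(x)\,\sigma_{b'}(y)\,\chi(x,w).$$
Their number is $\sum_Z|\B_Z|=|\Sigma|$, and their total degree is at most $T$.

Suppose that there is a non-trivial relation $\sum_\beta\sigma_b\sigma_{b'}\chi_\beta=0$ on $\Sigma$, with fixed numbers of variables. Here $\chi_\beta$ is a combination of the polynomials chosen for $K(\beta,h)$. Take the lexicographically last $\beta$ for which this combination is non-trivial, and choose $Z\in K(\beta,h)$ with $\chi_\beta(z^Z)\neq0$. On the part of $\Sigma$ with this $Z$, the relation expresses $\sigma_b\sigma_{b'}$ through lexicographically earlier products. Since $\beta\in\B_Z$, this contradicts Lemma \ref{sl2}(1) for the two factors.
\end{proof}

\subsection{Vanishing on the diagonal}

\begin{lemma}\label{lower} The space $(V_1\otimes V_2)^*\subset\CC[G_-\times G_-]$ has a basis whose orders of vanishing along the diagonal add up to at least $T_{12}$.
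\end{lemma}

\begin{proof}
Let $V_3$ be trivial. Then every $\beta\in\B_Z$ has the form $((a,r,0),(a',r',0))$, and $K(\beta,h)$ is a segment. Consider the triples $(\beta,h,j)$ with $0\le j<|K(\beta,h)|$. There are $\dim V_1\otimes V_2$ of them, and $T_{12}=\sum(r+r'+j)$. For each triple we construct a product with $r+r'+j$ factors vanishing on the diagonal.

Put $\zeta'=\zeta-\xi\eta$, and mark functions on the second copy of $G_-$ with a bar. We use the following elements of $V_{\omega_i}^*\otimes V_{\omega_{i'}}^*$, all of which vanish on the diagonal.
$$
\begin{array}{c|c|c|c}
(i,i')&\text{ordinary}&\text{selected}&\text{extreme}\\ \hline
(1,1)&\zeta-\bar\zeta&\xi-\bar\xi&\xi\bar\zeta-\zeta\bar\xi\\
(2,2)&\zeta'-\bar\zeta'&\zeta'\bar\eta-\eta\bar\zeta'&\eta-\bar\eta\\
(1,2)&\zeta-\bar\zeta'-\xi\bar\eta&&\\
(2,1)&\zeta'-\bar\zeta+\eta\bar\xi&&
\end{array}
$$

Represent $V_s$ by a column of $N_s$ cells. The lowest $m_s$ cells have color $1$, and the others have color $2$. Choose $Z,Z'\in K(\beta,h)$ with $Z-Z'=(j,-j,0)$. In column $s$, call the lowest $\min(Z_s,Z_s')$ cells {\em low}, the next $j$ cells {\em middle}, and the rest {\em high}. Match the middle cells of the two columns in increasing order.

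Since $\beta\in\B_Z\cap\B_{Z'}$, the lowest $r$ cells of each column are low and have color $1$. Similarly, the highest $r'$ cells of each column are high and have color $2$. Match these cells across the two columns, and assign the extreme factors to these $r+r'$ matches.

Add the number of low cells of color $1$ to the number of middle matches of colors $(1,1)$. The result is the smaller of $|\min(Z,m)|$ and $|\min(Z',m)|$, so it is at least $a+r$. We have used $2r$ of these cells, so we can select $a-r$ of the remaining cells and matches. In the same way, select $a'-r'$ objects among the unused high cells of color $2$ and the middle matches of colors $(2,2)$.

Assign to each middle match the selected or the ordinary factor, according to whether it was selected. Assign $\xi$ to a selected low cell and $\eta$ to a selected high cell. Assign $\zeta$ or $\zeta'$ to each remaining low cell, for color $1$ or $2$ respectively, and assign $1$ to each remaining high cell. Factors of single cells in the second column carry a bar. Every cell has been used once, so the product of all the factors lies in $(V_1\otimes V_2)^*$.

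It remains to prove linear independence. We take leading terms three times; each operation is multiplicative. First take the leading term along the diagonal, a polynomial in $\xi,\eta,\zeta,d\xi,d\eta,d\zeta$. Next take its part of highest degree in $\zeta,d\zeta$. Finally, put
$$\theta=d\zeta/\zeta,\qquad \mu=d\xi/\xi-\theta,\qquad \mu'=d\eta/\eta,$$
and take the part of highest degree in $\theta$. The ordinary factors give $\zeta\theta$. The selected factors give $\xi\theta$ and $\eta\zeta\theta$. The extreme factors give $\xi\zeta\mu$ and $\eta\mu'$. So our product gives
$$\xi^a\eta^{a'}\zeta^{h-a}\mu^r\mu'^{\,r'}\theta^j .$$
Different triples $(\beta,h,j)$ give different monomials.
\end{proof}

\subsection{The proof of Theorem \ref{three}}
Fix a basis of $V$ and regard $z_1,z_2,z_3$ as variables. Let $u'_i\in U$, $i=1,\ldots,\dim V$, be any homogeneous elements. By (\ref{action}), $\det(u_i'v)$ is a homogeneous polynomial in $z$ of degree $\sum\deg u'_i$.

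Suppose that $\phi\in V^*$ vanishes to order $d$ on the diagonal of the first two copies of $G_-$. Then $\phi(g(z_1),g(z_2),g(z_3))$ is divisible by $(z_1-z_2)^d$ for all $g\in\exp\n[t]$. Hence so is $\phi(uv)$ for all $u\in U$. By Lemma \ref{lower}, $\det(u'_iv)$ is divisible by
$$\Pi=(z_1-z_2)^{T_{12}\dim V_3}(z_1-z_3)^{T_{13}\dim V_2}(z_2-z_3)^{T_{23}\dim V_1}.$$
By Lemma \ref{add}, $\deg\Pi=T$. For the elements $u_i$ of Lemma \ref{upper}, the determinant is non-zero and has degree at most $T$. So it is a non-zero constant multiple of $\Pi$.

By Cramer's rule, for every homogeneous $u\in U$ we now have
\begin{equation}\label{cramer}
uv=\sum_ic_i(z)\,u_iv ,
\end{equation}
where $c_i$ is a homogeneous {\em polynomial} of degree $\deg u-\deg u_i$. Hence, for any distinct $z_1,z_2,z_3$, the vectors $u_iv$ with $\deg u_i\le d$ form a basis of $F^d$. The ideal $I(z)$ is spanned by the elements $u-\sum c_i(0)u_i$, so it does not depend on $z$.

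For associativity, replace $z_1,z_2$ by $\varepsilon z_1,\varepsilon z_2$, where $\varepsilon$ is a variable. The $U[\varepsilon]$-submodule $E\subset(V_1\otimes V_2)[\varepsilon]$ generated by the highest weight vector is $\oplus_d\,\varepsilon^dF^d(V_1\otimes V_2)$. Thus $E/\varepsilon E=V_1*V_2$.

Relation (\ref{cramer}) holds in $E\otimes V_3$. So $u-\sum c_i(0,0,z_3)u_i$ kills the generator of $(V_1*V_2)\otimes V_3$, where the two factors are placed at $0$ and $z_3\neq0$. Passing to the associated graded module, we see that $I(z)$ kills the generator of $(V_1*V_2)*V_3$. The two modules have the same dimension, so they are isomorphic. The other bracketing is treated in the same way. \qed

\begin{remark}\rm The proof shows that all degree bounds in Lemma \ref{upper} are attained. For a non-empty $K(\beta,h)$ with bounds $L,L'$, let $H_{\beta,h}(q)$ be the sum of $q^{\deg b}$ over all $b\in\M(L'-L)$ with first entry $h-|L|$. Then the graded character of $V_1*V_2*V_3$ is
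$$\sum_{\beta,h}q^{\deg\beta}H_{\beta,h}(q)\,e^{\lambda_1+\lambda_2+\lambda_3-h\alpha_1-(h-a+a')\alpha_2},$$
where $a,a'$ are the first entries of the two components of $\beta$.
\end{remark}

\section{Appendix: Three $sl_2$-modules}

The sets $\M(\nu)$ label monomial bases of triple fusion products for $sl_2$. Such bases are known, see \cite{cv}. We prove here the precise statements used above.

\begin{lemma}\label{sl2} Let $\Sigma_a(\nu)=\{A\in\N^3: A\le\nu,\ |A|=a\}$, and regard $\sigma_b$ as the function $A\mapsto\sigma_b(z^A)$.
\begin{enumerate}
\item The functions $\sigma_b$, for $b\in\M(\nu)$ with first entry $a$, form a basis of the functions on $\Sigma_a(\nu)$. None of them lies in the span of all the earlier $\sigma_{b'}$, including those with $b'\notin\M(\nu)$.
\item The sum of their degrees equals the number of pairs $A\sim A'$ in $\Sigma_a(\nu)$.
\item If $\nu_3=\nu_3'$, then
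$$|\M(\nu)\cap\M(\nu')|=(\nu_3+1)\,|\M(\nu_1,\nu_2,0)\cap\M(\nu_1',\nu_2',0)|.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $[p]$ be the irreducible $sl_2$-module of highest weight $p$, let $f$ be the lowering operator, and let $E=[\nu_1]\otimes[\nu_2]\otimes[\nu_3]$. Write $p_+=\max(p,0)$, so that $\kappa_r=r-\sum_s(r-\nu_s)_+$.

By the Clebsch--Gordan rule, the copies of $[\,|\nu|-2r]$ in $E$ correspond to the summands $[\nu_1+\nu_2-2j]$ of $[\nu_1]\otimes[\nu_2]$ with
\begin{equation}\label{cg}
(r-\nu_3)_+\le j\le(r-\nu_3)_++\kappa_r .
\end{equation}
So the number of elements of $\M(\nu)$ with first entry $a$ is the dimension of the weight space of weight $|\nu|-2a$, which is $|\Sigma_a(\nu)|$. In particular, $|\M(\nu)|=\prod_s(\nu_s+1)$.

(1) In $E$ we have
\begin{equation}\label{eval}
(ft^{k_1})\ldots(ft^{k_a})\,v=\sum_{A\in\Sigma_a(\nu)}\sym(x_1^{k_1}\ldots x_a^{k_a})\big|_{x=z^A}\ \bigotimes_s\frac{f^{A_s}v_s}{A_s!} .
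\end{equation}
Regard elements of $E^*$ as functions of $\xi(t)=\xi_0+\xi_1t+\xi_2t^2$. Let $b=(a,r,k)$ correspond to the monomial $\xi_0^i\xi_1^j\xi_2^k$ with $i=a-r$ and $j=r-k$. By (\ref{eval}) and the dimension count, it is enough to find, for each $b\in\M(\nu)$, an element of $E^*$ of degree $a$ in $\xi$ whose first monomial is $b$. Our order on monomials is compatible with multiplication.

By (\ref{hankel}), the atoms of content $(1,0)$ and types $(1,0)$, $(2,0)$, $(3,0)$ have first monomials $\xi_0$, $\xi_1$, $\xi_2$. The atom of content $(2,0)$ and type $(3,0)$ begins with $\pm(\xi_0\xi_2-\xi_1^2)$, so its first monomial is $\xi_0\xi_2$.

Take $k$ atoms attached to three points, of which $\min(i,k)$ have content $(2,0)$. Add $j$ atoms attached to two points, and $(i-k)_+$ atoms attached to one point. The product has first monomial $b$. It lies in $E^*$ if each $z_s$ is used at most $\nu_s$ times. This can be arranged when, for all $s\neq s'$,
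$$k\le\nu_s,\qquad j\le\nu_s+\nu_{s'}-2k,\qquad 2j+(i-k)_+\le|\nu|-3k .$$
Indeed, attach each two-point atom to the two points with the most room left. These inequalities follow from $a+r\le|\nu|$ and
$$k\le\kappa_r=\min_{s\ne s'}\big(r,\ \nu_s,\ \nu_s+\nu_{s'}-r,\ |\nu|-2r\big).$$

(2) Let $J_{12}$ act on the summand $[\nu_1+\nu_2-2j]\otimes[\nu_3]$ of $E$ by the number $j$. Define $J_{13}$ and $J_{23}$ similarly. A weight space of $[\nu_1]\otimes[\nu_2]$ of dimension $p$ meets the summands with $j=0,\ldots,p-1$, so it contributes $\binom p2$ to the trace of $J_{12}$. Hence the number of pairs $A\sim A'$ in $\Sigma_a(\nu)$ is the trace of $J_{12}+J_{13}+J_{23}$ on the corresponding weight space of $E$.

By (\ref{cg}), the trace of this operator on the multiplicity space of $[\,|\nu|-2r]$ is
$$(\kappa_r+1)\Big(\sum_s(r-\nu_s)_++\frac32\kappa_r\Big)=(\kappa_r+1)\Big(r+\frac{\kappa_r}2\Big)=\sum_{k=0}^{\kappa_r}(r+k).$$

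(3) Put $p=\min(\nu_1,\nu_2)$ and $p'=\nu_1+\nu_2$. Then
$$\min(\nu_1,r)+\min(\nu_2,r)=\min(2r,r+p,p').$$
So, for fixed $\nu_3$, the condition $b\in\M(\nu)$ depends on $\nu_1,\nu_2$ only through separate lower bounds on $p$ and on $p'$.

Take the smaller of the two values of $p$ for $\nu$ and $\nu'$, and likewise the smaller of the two values of $p'$. They still satisfy $2p\le p'$, so they come from some $(\nu''_1,\nu''_2)$. Then $\M(\nu)\cap\M(\nu')=\M(\nu_1'',\nu_2'',\nu_3)$, and the same holds with $\nu_3$ replaced by $0$. It remains to compare the cardinalities.
\end{proof}

\end{document}
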